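\documentclass[a4paper,oneside,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\swapnumbers
\theoremstyle{definition}
\newtheorem{Def}{Definition}[section]
\theoremstyle{plain}
\newtheorem{Prop}[Def]{Proposition}
\newtheorem{Lem}[Def]{Lemma}
\newtheorem{Thm}[Def]{Theorem}
\newtheorem{Cor}[Def]{Corollary}
\theoremstyle{remark}
\newtheorem{Rq}[Def]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Comm}{\mathrm{Comm}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\cal}[1]{\mathcal{#1}}
\newcommand{\cf}{\mathfrak{c}}
\newcommand{\one}{\mathbf{1}}

\title{Commensurators of non-uniform lattices\\ acting on Bruhat-Tits trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

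\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a simply connected simple group of rank one over a non-archimedean local field of characteristic $\neq 2$, and let $X$ be its Bruhat-Tits tree. We prove that every lattice in $G$, arithmetic or not, has a dense commensurator in the group of all type-preserving automorphisms of $X$. This extends theorems of Liu on uniform lattices and of Mozes on $\SL_2(\F_p[t])$. We deduce it from a necessary and sufficient condition for density, valid for any lattice of a biregular tree whose quotient is a finite graph with cusps. The same method decides when two groups $\SL_2(A)$, attached to pointed curves over $\F_q$, are commensurable up to an automorphism of the tree. This happens exactly when the zeta functions of the curves vanish to the same order at $s=1/2$.
\end{abstract}

\section{Introduction}\label{sec intro}

Let $X$ be a locally finite biregular tree and let $\Aut^+(X)$ be its group of type-preserving automorphisms. Two subgroups are \emph{commensurable} if their intersection has finite index in both. The \emph{commensurator} $\Comm(\Gamma)$ of a lattice $\Gamma\subset\Aut^+(X)$ consists of the $g\in\Aut^+(X)$ such that $g\Gamma g^{-1}$ and $\Gamma$ are commensurable. By a theorem of Margulis, an irreducible lattice in a semisimple Lie group is arithmetic if and only if its commensurator is dense. For this reason, density of $\Comm(\Gamma)$ is used as the definition of arithmeticity for tree lattices. In the uniform case the picture is complete.

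\begin{Thm}\cite{Le,BK,Li}\label{thm uniform}
Any two uniform lattices in $\Aut^+(X)$ are commensurable up to conjugacy, and their commensurators are dense.
\end{Thm}

Both assertions fail for general non-uniform lattices. Bass and Lubotzky \cite{BL} construct lattices with a discrete commensurator, and Farb and Hruska \cite{FH} distinguish uncountably many commensurability classes by growth invariants. This leaves two problems, discussed in \cite{BL,FH,FHT}: to decide which non-uniform lattices have a dense commensurator, and to decide which ones are commensurable. The basic test case is that of lattices in rank one groups over local fields, acting on their Bruhat-Tits trees. Here the first positive result concerns Nagao's lattice.

\begin{Thm}\cite{Mo}\label{thm mozes}
The commensurator of $\mathrm{PSL}_2(\F_p[t])$ is dense in the automorphism group of the $(p+1)$-regular tree.
\end{Thm}

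Abramenko and R\'emy \cite{AR} extended this to many lattices of Nagao type, among them many that come from Moufang twin trees. In all these examples the quotient graph is a single ray. The recent work of Le Boudec and Reid \cite{LBR} and of Le Boudec \cite{LB} on commensurators of tree lattices deals with the uniform case. We know of no earlier density theorem that covers $\SL_2(A)$ for an arbitrary curve, or the non-arithmetic non-uniform lattices built by Lubotzky in \cite{Lu}. The latter seem the hardest to reach, since there is no group of rational points to supply commensurating elements.\\

Our starting point is the description of quotient graphs given by Arenas-Carmona, Bravo, Loisel and Lucchini Arteche in \cite{ABLL} for $\mathrm{SU}(3)$, which follows the work of Serre \cite{Se} and Mason \cite{Ma} on $\SL_2$. They use the Riemann-Roch Theorem to show that, far enough along a cusp, the unipotent stabilizer of a vertex is transitive on the edges pointing away from the cusp. The quotient is then a body with finitely many rays attached, and the group is assembled from the body and the cusp groups.

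We use this description to build lattices. The transitivity implies that a certain central element of the Iwahori-Hecke algebra acts along each ray as a sum of two translations. Suitable polynomials in this element then have non-negative matrices on the quotient graph, after a correction of finite rank. They take the place of the Hecke operators that a non-arithmetic lattice lacks. Their entries tell us how many vertices and cusps to glue in order to assemble a common subgroup of finite index. In order to compare two different curves, we obtain the required matrix from the Riemann-Roch Theorem.

Several tools are borrowed. Building covers from solutions of gluing equations goes back to Leighton \cite{Le}, see also \cite{Wo}. The central elements are those of Bernstein (cf.~\cite{Lus}). Constant terms and the counting of line subbundles belong to the theory of Eisenstein series over function fields \cite{Ha}.

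\section{Context and main results}\label{sec context}

The vertices of $X$ have type $0$ or $1$, and those of type $i$ have valency $q_i+1$, with $q_i\geq 2$. We put $Q=q_0q_1$, and we read the index of $q_n$ modulo $2$. A \emph{height} centered at an end $\xi$ is an integer valued function $h$ on vertices that is congruent to the type modulo $2$ and increases by $1$ at each step towards $\xi$. The \emph{horoball} $B_\xi(n)$ is the subtree spanned by the vertices of height at least $n$.

\begin{Def}\label{def gf}
A discrete subgroup $\Gamma\subset\Aut^+(X)$ is a \emph{geometrically finite lattice} if there are finitely many $\Gamma$-orbits of ends, whose elements are called \emph{cusps}, a height $h_\xi$ for each cusp with $h_{\gamma\xi}\circ\gamma=h_\xi$ for $\gamma\in\Gamma$, and an integer $n_0$, such that:
\begin{itemize}
\item the horoballs $B_\xi(n_0)$ are pairwise disjoint;
\item the stabilizer $\Gamma_\xi$ is transitive on the vertices of height $n$, for every $n\geq n_0$;
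\item the edges lying in none of these horoballs form finitely many $\Gamma$-orbits.
\end{itemize}
\end{Def}

Thus $\Gamma\backslash X$ is a finite graph with one ray attached for each orbit of cusps (cf.~\cite{Pa}). Given a cusp $\xi$, choose a ray $(x_n)_{n\geq n_0}$ towards $\xi$ with $h_\xi(x_n)=n$. The \emph{cusp group} $\Delta=\Gamma_\xi$ is the increasing union of the finite groups $\Delta_n=\Gamma_{x_n}$, and $[\Delta_n:\Delta_{n-1}]=q_n$ for $n>n_0$.

\begin{Def}
Let $\Delta'$ and $\Delta$ be cusp groups, possibly of different lattices, and let $s$ be an even integer. A \emph{shift of length $s$} from $\Delta'$ to $\Delta$ is an isomorphism $\alpha:D'\to D$ between subgroups of finite index such that $\alpha(D'\cap\Delta'_n)=D\cap\Delta_{n+s}$ for all large $n$.
\end{Def}

Our main result says that density depends only on the cusp groups.

\begin{Thm}\label{main criterion}
Let $\Gamma$ be a geometrically finite lattice. Then $\Comm(\Gamma)$ is dense in $\Aut^+(X)$ if and only if every cusp group is residually finite and has a shift of non-zero length to itself.
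\end{Thm}

In \S\ref{sec app} we verify this condition for lattices in algebraic groups.

\begin{Thm}\label{main rank one}
Let $\K$ be a non-archimedean local field of characteristic $\neq 2$. Let $G$ be a simply connected, absolutely almost simple $\K$-group of $\K$-rank one, with Bruhat-Tits tree $X$. Then the image in $\Aut^+(X)$ of every lattice of $G(\K)$ has a dense commensurator.
\end{Thm}

This applies in particular to the groups $G(A)$ of \cite{ABLL}, when the constant field is finite.

We turn to the other half of Theorem \ref{thm uniform}. Let $C$ be a smooth, projective, geometrically integral curve over $\F_q$, where $q$ is any prime power. Let $P\in C(\F_q)$ and let $A$ be the ring of functions that are regular outside $P$. The group $\Gamma_A=\SL_2(A)/\{\pm1\}$ is a geometrically finite lattice on the $(q+1)$-regular tree $X$ \cite[II.2]{Se}. Write $r(C)$ for the order of vanishing of the zeta function of $C$ at $s=1/2$.

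\begin{Thm}\label{main zeta}
Let $(C,P)$ and $(C',P')$ be two such pairs over $\F_q$, with rings $A$ and $A'$. Then $\Gamma_A$ is commensurable with an $\Aut(X)$-conjugate of $\Gamma_{A'}$ if and only if $r(C)=r(C')$.
\end{Thm}

In particular, $\Gamma_A$ is commensurable with a conjugate of Nagao's lattice if and only if $\zeta_C(1/2)\neq0$. For each $q$, the groups $\Gamma_A$ fall into infinitely many classes (Corollary \ref{cor infinite}).

\begin{Rq}
Theorems \ref{main criterion} and \ref{main zeta} involve no restriction on the characteristic. In characteristic $2$, our proof of Theorem \ref{main rank one} still applies to $\SL_2$, but we do not treat groups whose root system is non-reduced. In Theorem \ref{main zeta} we only consider points of degree one.
\end{Rq}

\section{Notations and preliminaries}\label{sec prelim}

\subsection{Cusps and shifts}

\begin{Lem}\label{lem cusps}
Let $\Gamma$ and $\Gamma'$ be geometrically finite lattices, with cusp groups $\Delta=\Gamma_\xi$ and $\Delta'=\Gamma'_{\xi'}$.
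\begin{enumerate}
\item An end is a cusp of $\Gamma$ if and only if the orders of the vertex stabilizers tend to infinity along a ray towards it. In particular, commensurable lattices have the same cusps.
\item A shift $\alpha:D'\to D$ of length $s$ induces an $\alpha$-equivariant isomorphism $B_{\xi'}(n)\to B_\xi(n+s)$ for all large $n$.
\item If $\Delta$ and $\Delta'$ have elementary abelian $p$-subgroups of finite index, then they are residually finite, and there are shifts of every even length from $\Delta'$ to $\Delta$.
\end{enumerate}
\end{Lem}

\begin{proof}
The vertices outside the horoballs $B_\xi(n_0+1)$ form finitely many orbits. Hence a ray along which the orders tend to infinity eventually stays in one of these horoballs, and then it converges to its center. The converse is clear. This proves 1.

For large $n$ we have $D\Delta_n=\Delta$, so that $D$ is transitive on the vertices of height $n$. The same holds for $D'$. The map $\delta x'_n\mapsto\alpha(\delta)x_{n+s}$ is therefore well defined and bijective, and it preserves adjacency. This proves 2.

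Let $D\subset\Delta$ be elementary abelian of finite index. It is residually finite, hence so is $\Delta$. For large $n$, the subgroup $D\cap\Delta_{n-1}$ has a complement $E_n$ of order $q_n$ in $D\cap\Delta_n$. Define $E'_n$ in the same way. For $N$ large, any family of isomorphisms $E'_n\to E_{n+s}$ gives a shift $\bigoplus_{n>N}E'_n\to\bigoplus_{n>N}E_{n+s}$. This proves 3.
\end{proof}

Shifts can be inverted, and they can be composed after restriction to subgroups of finite index. So a cusp group that has a shift of length $s$ to itself has one of every length in $s\Z$.

\subsection{Averaging operators and constant terms}

Let $Y$ be the set of $\Gamma$-orbits of unoriented edges of $X$. We give the orbit of $\varepsilon$ the mass $\mu=1/|\Gamma_\varepsilon|$, so that $\mu(Y)<\infty$. Let $\cal F(Y)$ be the space of real functions on $Y$, which we view as $\Gamma$-invariant functions on edges. We write $\langle f,f'\rangle=\sum_e\mu(e)f(e)f'(e)$.

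Let $\xi_j$ represent the orbits of cusps, with rays $(x_{j,n})$. The height of an edge is that of its lower endpoint. For $n\geq n_0$, the edges of $\xi_j$-height $n$ give a single element $e_{j,n}\in Y$, and $\mu(e_{j,n})=\mu(e_{j,n-1})/q_n$ for $n>n_0$. The remaining elements of $Y$ form a finite set $Y^\circ$, the \emph{body}.

For $i=0,1$, let $P_if(\varepsilon)$ be the mean of $f$ over the star of the endpoint of $\varepsilon$ of type $i$. Each $P_i$ is an orthogonal projection of $L^2(Y)$, and a function fixed by both is constant. The operator
\begin{equation}\label{eq Z}
Z:=1+Q-(q_0+1)(q_1+1)(P_0-P_1)^2
\end{equation}
commutes with $P_0$ and $P_1$, because these are idempotents.

The \emph{constant term} of $f$ at $\xi_j$ is the sequence $C_jf:\Z\to\mathbb R$ defined as follows. Take $N>\max(n,n_0)$, and let $C_jf(n)$ be the mean of $f$ over the edges of height $n$ that lie below $x_{j,N}$. By the transitivity in Definition \ref{def gf}, this does not depend on $N$, and
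\begin{equation}\label{eq deep}
C_jf(n)=f(e_{j,n})\qquad\text{for }n\geq n_0.
\end{equation}
A vertex of height $n$ lies on one edge of height $n$ and on $q_n$ edges of height $n-1$. Hence $C_jP_i=P_iC_j$, if we let $P_i$ act on sequences by
\begin{equation}\label{eq P seq}
P_i\varphi(n)=P_i\varphi(n-1)=\frac{\varphi(n)+q_n\varphi(n-1)}{q_n+1}\qquad\text{for }n\equiv i \pmod 2.
\end{equation}
These operators commute with the translation $\tau\varphi(n)=\varphi(n+2)$. Substituting \eqref{eq P seq} in \eqref{eq Z}, one finds that $Z$ acts on sequences as
\begin{equation}\label{eq Z seq}
Z=\tau+\tau^*,\qquad\text{where }\tau^*:=Q\tau^{-1}.
\end{equation}
Note that $\tau^*$ is the adjoint of $\tau$ for the masses $\mu(e_{j,n})$.

\section{Intertwiners and positivity}\label{sec positivity}

In this section and the next, $\Gamma$ and $\Gamma'$ are geometrically finite lattices on $X$. Objects attached to $\Gamma'$ carry a prime.

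\begin{Def}
An \emph{intertwiner} is an operator $M:\cal F(Y)\to\cal F(Y')$, given by a matrix, that commutes with $P_0$ and $P_1$ and has the following form. There are Laurent polynomials $a_{j'j}$ such that, up to finitely many entries, $M$ is the operator whose value is $0$ on the body and
\[\sum_j\big(a_{j'j}(\tau)f_j\big)(n)\quad\text{at }e'_{j',n},\qquad\text{where }f_j(n)=f(e_{j,n}).\]
The family $(a_{j'j})$ is the \emph{symbol} of $M$, and $m(e',e)=\langle M\one_e,\one_{e'}\rangle$ is its \emph{kernel}.
\end{Def}

Every row and every column of an intertwiner is finitely supported. Intertwiners can be composed, and their symbols multiply. The adjoint of $M$ is an intertwiner, whose symbol consists of positive multiples of the $a_{j'j}(\tau^*)$. By \eqref{eq deep} and \eqref{eq Z seq}, the operator $Z$ is an intertwiner with scalar symbol $\tau+\tau^*$.

\begin{Lem}\label{lem rows}
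If the symbol of $M$ has non-negative coefficients, then $m(e',e)\geq0$ unless both $e'$ and $e$ lie in the respective bodies.
\end{Lem}

\begin{proof}
Fix $j'$ and set $Df=C'_{j'}Mf-\sum_ja_{j'j}(\tau)C_jf$. For all large $n$, we have $Df(n)=0$ for every $f$. Moreover, $D$ commutes with the $P_i$. If $Df(n)=0$ for every $f$, we apply this to $f$ and to $P_if$, with $i\equiv n$, and \eqref{eq P seq} gives $Df(n-1)=0$. Hence $D=0$.

Constant terms are averages. So \eqref{eq deep} shows that $Mf(e'_{j',n})\geq0$ whenever $f\geq0$ and $n\geq n'_0$. This settles the case where $e'$ is outside the body. The other case follows by considering the adjoint.
\end{proof}

Let $\cal H=\ker P_0\cap\ker P_1\subset L^2(Y)$. If $f\in\cal H$ and $n>n_0$, then $f(e_{j,n})=-q_nf(e_{j,n-1})$. The terms $\mu(e_{j,n})f(e_{j,n})^2$ are therefore non-decreasing in $n$, so they all vanish. It follows that $\cal H$ is supported on the body, and that the orthogonal projection $\Pi$ onto $\cal H$ is an intertwiner with symbol $0$.

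Define $Z_0=2$, $Z_1=Z$ and $Z_{N+1}=ZZ_N-QZ_{N-1}$. Then $Z_N$ has symbol $\tau^N+Q^N\tau^{-N}$.

\begin{Prop}\label{prop positive}
Let $M$ be an intertwiner whose symbol has non-negative coefficients and such that $M1$ is a positive constant. Let $S\subset Y'\times Y$ be finite. Then, for all large $N$, the kernel of
\[M_N:=M\,(Z_N-Q^N\Pi)\]
is non-negative everywhere and positive on $S$.
\end{Prop}

\begin{proof}
The symbol of $M_N$ has non-negative coefficients. By Lemma \ref{lem rows}, only the finitely many entries in $Y'^\circ\times Y^\circ$ can be negative. It is thus enough to prove that each fixed entry is positive for large $N$.

Since $0\leq(P_0-P_1)^2\leq1$, the spectrum of $Z$ on $L^2(Y)$ is contained in $[-q_0-q_1,\,1+Q]$. We have $Z_N=p_N(Z)$, where $p_N(z)$ is the sum of the $N$-th powers of the roots of $T^2-zT+Q$. For $z=1+Q$ the roots are $Q$ and $1$. For any other $z$ in the interval both roots have modulus less than $Q$, because $q_0+q_1<1+Q$. By the spectral theorem and dominated convergence, $Q^{-N}Z_N$ converges strongly to the projection onto $\ker(P_0-P_1)$.

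If $P_0f=P_1f$, then this function is constant and $f-P_0f\in\cal H$. So the kernel above is the orthogonal sum of $\cal H$ and the constants. Hence $Q^{-N}Z_N-\Pi$ converges strongly to the projection onto the constants. As $M^*\one_{e'}$ is finitely supported, we get
\[Q^{-N}\langle M_N\one_e,\one_{e'}\rangle\longrightarrow\frac{\mu(e)}{\mu(Y)}\,\langle M1,\one_{e'}\rangle>0.\qedhere\]
\end{proof}

\section{Assembling a common subgroup}\label{sec gluing}

We call $(j',j,s)$ a \emph{diagonal} of $M$ if the coefficient of $\tau^{s/2}$ in $a_{j'j}$ is non-zero. The \emph{label} of a pair of edges $(\varepsilon',\varepsilon)$ is $(\Gamma'\varepsilon',\Gamma\varepsilon)\in Y'\times Y$, and its \emph{mass} is the value of the kernel $m$ there.

\begin{Prop}\label{prop gluing}
Let $M$ be an intertwiner with non-negative kernel. Assume that the cusp groups of $\Gamma'$ are residually finite, and that for each diagonal $(j',j,s)$ there is a shift of length $s$ from $\Gamma'_{\xi'_{j'}}$ to $\Gamma_{\xi_j}$. Let $\psi$ be a type-preserving isomorphism between two balls of $X$ of positive radius, such that all the pairs $(\varepsilon',\psi\varepsilon')$ have labels of positive mass. Then $\psi$ extends to some $g\in\Aut^+(X)$ such that $g\Gamma'g^{-1}$ and $\Gamma$ are commensurable.
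\end{Prop}

\begin{proof}
For $i=0,1$, a label determines a pair of orbits of vertices of type $i$, which we call its \emph{$i$-th end}. Fix a large integer $n_1$. For each diagonal and each $n\geq n_1$, we say that the label $(e'_{j',n},e_{j,n+s})$ and the pair $(\Gamma'x'_{j',n},\Gamma x_{j,n+s})$ are \emph{far}. We take $n_1$ large enough for the following to hold:
\begin{itemize}
\item no pair $(x',\psi x')$ is far;
\item a label of positive mass that has a far end is either far or of the form $(e'_{j',n_1-1},e_{j,n_1-1+s})$, for a diagonal $(j',j,s)$;
\item for each diagonal, a chosen shift induces an isomorphism as in Lemma \ref{lem cusps}.2 with $n=n_1-1$.
\end{itemize}
Only finitely many labels of positive mass are not far. We realize them with pieces of two kinds.\\

A \emph{star piece} is an isomorphism $\sigma$ from the star of a vertex $x'$ to the star of a vertex $x$ of the same type $i$. It has one \emph{port} for each edge $\varepsilon'$ at $x'$. This port is on \emph{side} $i$ and carries the label of $(\varepsilon',\sigma\varepsilon')$.

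Let $(x',x)$ represent a pair of orbits of type $i$ that is not far. For an edge $\varepsilon$ at $x$, let $\nu(\varepsilon)=[\Gamma_x:\Gamma_\varepsilon]$, which is the number of edges at $x$ in the orbit of $\varepsilon$. Define $\nu'$ likewise. Consider the square matrix
\[\left(\frac{m(\Gamma'\varepsilon',\Gamma\varepsilon)}{\nu'(\varepsilon')\,\nu(\varepsilon)}\right)_{\varepsilon'\ni x',\ \varepsilon\ni x}.\]
Let $f$ be the indicator function of the edges that have an endpoint in $\Gamma x$. The row of $\varepsilon'$ has sum $Mf(\varepsilon')/|\Gamma'_{x'}|$. This does not depend on $\varepsilon'$, since $P_iMf=MP_if=Mf$. Using the adjoint, we see that the column sums are constant too. By Birkhoff's theorem, the matrix is a non-negative combination of permutation matrices.

This gives weighted star pieces whose ports have total weight $m(e',e)$ on each label $(e',e)$ with $i$-th end $(\Gamma'x',\Gamma x)$. The restrictions of $\psi$ to the stars of the inner vertices of its domain only involve positive entries. Subtracting small multiples of them before applying Birkhoff's theorem, we may assume that they occur with positive weight.\\

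A \emph{cusp piece} is attached to each diagonal $(j',j,s)$. Let $\alpha$ be the chosen shift and let $t$ be the induced isomorphism of horoballs. By residual finiteness, the domain of $\alpha$ contains a normal subgroup $D$ of finite index in $\Gamma'_{\xi'_{j'}}$ that meets the stabilizer of $x'_{j',n_1-1}$ trivially. Then $D$ acts freely, with finitely many orbits, on the edges of height $n_1-1$. The piece consists of the horoball $B_{\xi'_{j'}}(n_1)$ with these edges attached, the group $D$, and the maps $t$ and $\alpha$. Its ports are the $D$-orbits of the attached edges. They are on side $n_1$ modulo $2$, and they all carry the label $(e'_{j',n_1-1},e_{j,n_1-1+s})$. We weight the piece so that the total weight of its ports is the mass of this label.\\

We now have finitely many pieces with positive weights. For every label, the ports on side $0$ and the ports on side $1$ have the same total weight. These conditions form a homogeneous linear system with integer coefficients, so there is also a solution in positive integers, as large as we wish. Take that many copies of each piece, and match each port with a port that has the same label and is on the other side. We start by matching distinct copies of the stars of $\psi$ as they are joined in its domain.

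For each match, represent the two ports by pairs of edges, and choose an element of $\Gamma'\times\Gamma$ that carries one pair to the other. For the matches prescribed by $\psi$ we choose the identity. Keep only the connected component containing the stars of $\psi$, and take one of them as base vertex. This is a finite graph of groups, whose edge groups are trivial and whose vertex groups are trivial or equal to one of the groups $D$. Let $\Lambda$ be its fundamental group \cite[I.5]{Se}. The chosen elements, together with the maps $\delta\mapsto(\delta,\alpha(\delta))$, assign an element of $\Gamma'\times\Gamma$ to every path in the graph of groups. In particular, they define a homomorphism $(\rho',\rho):\Lambda\to\Gamma'\times\Gamma$.

Replace each vertex of the Bass-Serre tree of $\Lambda$ by a copy of its piece, and glue the copies along the matched edges. Since the groups $D$ act freely on the attached edges, each of these is used exactly once. We obtain a tree $\tilde X$ with an action of $\Lambda$. Every piece has two maps to $X$, namely the inclusion and either $\sigma$ or $t$. Translating them by the element assigned to the path from the base vertex, we get maps $\phi',\phi:\tilde X\to X$, which are equivariant for $\rho'$ and $\rho$ respectively. They are bijective on every star, hence they are isomorphisms. The automorphism $g=\phi\phi'^{-1}$ preserves types, extends $\psi$, and conjugates $\rho'(\Lambda)$ to $\rho(\Lambda)$.

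Finally, $\Lambda$ acts faithfully on $\tilde X$, since the centers of the star pieces have trivial stabilizers. It has finite covolume, since there are finitely many pieces and each $D$ has finite index in a cusp group. Thus $\rho'(\Lambda)$ and $\rho(\Lambda)$ have finite index in $\Gamma'$ and $\Gamma$ respectively.
\end{proof}

\section{Proof of the main result}\label{sec proof}

\begin{proof}[Proof of Theorem \ref{main criterion}]
Assume that the cusp groups satisfy the stated conditions. There is then an integer $N_0>0$ such that each of them has shifts to itself of all lengths in $2N_0\Z$. Let $\psi$ be the restriction to a ball of an arbitrary element of $\Aut^+(X)$. Apply Proposition \ref{prop positive} with $\Gamma'=\Gamma$, with $M$ the identity, and with $S$ the set of labels of $\psi$. Choose $N$ large and divisible by $N_0$. The diagonals of $M_N$ are the triples $(j,j,\pm2N)$, so Proposition \ref{prop gluing} applies. It extends $\psi$ to an element of $\Comm(\Gamma)$. Hence $\Comm(\Gamma)$ is dense.\\

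Conversely, assume that $\Comm(\Gamma)$ is dense. Let $R$ be the intersection of all subgroups of finite index in $\Gamma$. It is unchanged when $\Gamma$ is replaced by a commensurable group, so it is normalized by $\Comm(\Gamma)$. Being discrete, it is closed, and hence normal in $\Aut^+(X)$. By discreteness again, any $\gamma\in R$ commutes with the pointwise stabilizer of some ball. For each half-tree far from this ball, that stabilizer contains the automorphisms supported on the half-tree. So $\gamma$ preserves all these half-trees, and $\gamma=1$. Thus $\Gamma$ is residually finite, and so are its cusp groups.

Suppose now that the group of some cusp $\xi$ has no shift of non-zero length. If $g\in\Comm(\Gamma)$ fixes $\xi$, then $gx_n=x_{n+s}$ for some even $s$ and all large $n$, and conjugation by $g$ is a shift of length $s$. Hence $s=0$. It follows that, for $g\in\Comm(\Gamma)$, the horoball $gB_\xi(n)$ only depends on $n$ and on its center $g\xi$. This center is a cusp by Lemma \ref{lem cusps}.1, so for fixed $n$ these horoballs form finitely many $\Gamma$-orbits. For large $n$, each of them is therefore contained in the corresponding $B_{g\xi}(n_0+2)$. Their union is invariant under $\Comm(\Gamma)$ and contains vertices of both types, but it does not contain $x_{n_0}$. This is impossible, as a dense subgroup is transitive on the vertices of each type.
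\end{proof}

\section{Application to groups of rank one}\label{sec app}

Let $\K$ and $G$ be as in Theorem \ref{main rank one}. We use the following result of Raghunathan and Lubotzky. For the arithmetic subgroups of $\mathrm{SU}(3)$, an explicit form of it is proved in \cite{ABLL}.

\begin{Thm}[\cite{Ra}, {\cite[Th.~6.1]{Lu}}, see also \cite{Ba}]\label{thm RL}
The image in $\Aut^+(X)$ of a lattice $\Gamma\subset G(\K)$ is geometrically finite. Let $\xi$ be a cusp, and let $U$ be the group of $\K$-points of the unipotent radical of the parabolic subgroup fixing $\xi$. Then $\Gamma\cap U$ is cocompact in $U$ and has finite index in $\Gamma_\xi$.
\end{Thm}

There are no cusps in characteristic $0$, so we assume that $\K$ has characteristic $p>2$. If the relative root system of $G$ is reduced, then $U$ is a $\K$-vector space, and Lemma \ref{lem cusps}.3 applies.

Otherwise, by the classification in \cite[\S4]{Ti}, the group $G$ is isogenous to the special unitary group of an $\epsilon$-hermitian form of Witt index one over $\mathbb D$. Here $\epsilon=\pm1$, and $\mathbb D$ is a quadratic extension or a quaternion division algebra over $\K$, with its standard involution. Let $(V_1,b)$ be the anisotropic part of the form, and put $\mathbb D_\pm=\{z\in\mathbb D:\bar z=\pm\epsilon z\}$ and $V_2=\mathbb D_-$. Then $U=V_1\times V_2$, with the law
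\[(v,z)(v',z')=\big(v+v',\,z+z'+\tfrac12\omega(v,v')\big),\qquad\omega(v,v')=b(v,v')-b(v',v).\]
A maximal split torus of the parabolic subgroup acts on $U$ by dilations $\delta_\lambda(v,z)=(\lambda v,\lambda^2z)$, and every $\lambda\in\K^*$ has a power that occurs in this way. We write $\perp$ for orthogonality with respect to $\omega$.

\begin{Lem}\label{lem heisenberg}
For $v\in V_1\smallsetminus\{0\}$, the map $\omega(v,\cdot):V_1\to V_2$ is surjective, and $v^{\perp\perp}=\K v$.
\end{Lem}

\begin{proof}
The map $b(v,\cdot)$ is onto $\mathbb D$, and $z\mapsto z-\epsilon\bar z$ maps $\mathbb D$ onto $\mathbb D_-$ with kernel $\mathbb D_+$. This gives surjectivity, and it shows that $v^\perp=\{v':b(v,v')\in\mathbb D_+\}$.

Let $w\in v^{\perp\perp}$. Then $b(w,\cdot)$ maps the $b$-orthogonal of $v$, which is a $\mathbb D$-subspace, into $\mathbb D_+\neq\mathbb D$. So it vanishes there, and $w=vd$ for some $d\in\mathbb D$ with $\bar d\,\mathbb D_+\subset\mathbb D_+$. Since $\mathbb D_+$ is either a line or the space of pure quaternions, this forces $d\in\K$.
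\end{proof}

\begin{Lem}\label{lem dilation}
Let $D$ be a discrete cocompact subgroup of $U$. Let $W_1$ be its projection to $V_1$ and let $W_2=D\cap V_2$. Then each $W_i$ is discrete and cocompact in $V_i$, and there is $\lambda\in\K$, with $|\lambda|>1$, such that $\lambda W_i$ is commensurable with $W_i$ for $i=1,2$.
\end{Lem}

\begin{proof}
The group $W_1$ is cocompact, the group $W_2$ is discrete, and taking commutators gives $\omega(W_1,W_1)\subset W_2$. Choose a basis $(u_k)$ of $V_1$ inside $W_1$. The linear map $v\mapsto(\omega(u_k,v))_k$ is injective by Lemma \ref{lem heisenberg}. Hence
\[W_1^+:=\{v\in V_1:\omega(u_k,v)\in W_2\text{ for all }k\}\]
is discrete. It contains $W_1$, necessarily with finite index. For $u\in W_1\smallsetminus\{0\}$, the subgroup $\omega(u,W_1)$ is cocompact in $V_2$ by Lemma \ref{lem heisenberg}. So $W_2$ is cocompact and contains it with finite index.

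Note that if a linear map sends $W_1$ to a discrete set, then $W_1$ meets its kernel in a cocompact subgroup of that kernel. Indeed, an element of the kernel is within bounded distance of some $w\in W_1$, and the image of $w$ lies in a fixed finite set. Applying this to $\omega(u,\cdot)$, we find a basis $(v_k)$ of $u^\perp$ inside $W_1$. Applying it to $(\omega(v_k,\cdot))_k$, we see that $W_1\cap\K u$ is cocompact in $u^{\perp\perp}=\K u$.

Choose $\lambda$ with $|\lambda|>1$ and $\lambda u\in W_1$. Both $\omega(u,W_1)$ and $\lambda\,\omega(u,W_1)=\omega(\lambda u,W_1)$ have finite index in $W_2$. Hence $\lambda W_2$ is commensurable with $W_2$. It follows that $\lambda W_1^+$ is commensurable with $W_1^+$, which concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main rank one}]
By Theorems \ref{main criterion} and \ref{thm RL}, it suffices to show that $D=\Gamma\cap U$ is residually finite and has a shift of non-zero length. Only the non-reduced case remains. Let $U_n$ be the stabilizer of $x_n$ in $U$. These compact open subgroups increase to $U$, and $D$ is filtered by the $D\cap U_n$.

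As $p$ is odd, $D$ contains $\frac12\omega(W_1,W_1)$, so it is an $\F_p$-subspace of $V_1\times V_2$. Choose a compact open subgroup $O\subset V_2$ with $V_2=W_2+O$. By lifting an $\F_p$-basis of $W_1$, we find a linear map $\theta:W_1\to O$ whose graph lies in $D$. Then $(v,z)\mapsto(v,\theta(v)+z)$ is an isomorphism from the subgroup $D^\flat=W_1\times W_2$ of $U$ onto $D$. It preserves membership in $U_n$ as soon as $O\subset U_n$. So we may replace $D$ by $D^\flat$.

Take $\lambda$ as in Lemma \ref{lem dilation}. After replacing it by a power, $\delta_\lambda$ is conjugation by an element of the split torus. This element translates an apartment with end $\xi$ by some even $s\neq0$, so that $\delta_\lambda(U_n)=U_{n+s}$ for large $n$. Since $\delta_\lambda(D^\flat)$ is commensurable with $D^\flat$, the map $\delta_\lambda$ restricts to a shift of length $s$. Finally, the subgroups $D^\flat\cap\delta_\lambda^k(D^\flat)$, for $k\geq0$, have finite index in $D^\flat$. Their intersection is trivial, because $D^\flat$ is discrete and $|\lambda|>1$.
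\end{proof}

\section{Riemann-Roch and the commensurability class of $\SL_2(A)$}\label{sec RR}

In this section $q_0=q_1=q$ and $Q=q^2$. Let $(C,P)$ be as in \S\ref{sec context}, with function field $K$ and genus $g$. We have
\[\zeta_A(u):=\sum_{0\neq\cf\subset A}u^{\deg\cf}=\frac{L(u)}{1-qu},\]
where $\cf$ runs over the ideals of $A$ and $L$ is the numerator of the zeta function of $C$. By Weil's theorem, the zeros of $L$ have modulus $q^{-1/2}$. So the only possible positive zero of $L$ is $q^{-1/2}$, and its multiplicity is $r(C)$.

We recall the dictionary of \cite[II.2]{Se}. A vertex $x$ of type $0$ corresponds to a vector bundle $\cal V$ on $C$ that extends $A^2$ and has trivial determinant. The edges at $x$ correspond to the lines $\ell$ in the fiber of $\cal V$ at $P$. The cusps of $\Gamma_A$ are the lines $\xi\subset K^2$. Each one defines a line subbundle $\cal N_\xi\subset\cal V$, and we take $h_\xi(x)=2\deg\cal N_\xi$. The edge from $x$ towards $\xi$ is given by the fiber of $\cal N_\xi$ at $P$. The unipotent elements of $\Gamma_A$ fixing $\xi$ form an elementary abelian subgroup $U_\xi$ of finite index in the cusp group.

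\subsection{The order of vanishing is an invariant}

For distinct cusps $\xi$ and $\eta$, the function $h_\xi+h_\eta$ is constant on the geodesic joining them. We write $-2d(\xi,\eta)$ for its value.

\begin{Lem}\label{lem pairs}
For every cusp $\eta$, summing over the $U_\eta$-orbits of cusps $\xi\neq\eta$, we have
\[\sum_\xi u^{d(\xi,\eta)}=\Phi_A(u):=\frac{\zeta_A(qu)}{\zeta_A(u)}.\]
This function has a pole of order exactly $r(C)$ at $u=q^{-1/2}$.
\end{Lem}

\begin{proof}
At a vertex of type $0$ on the geodesic, the map $\cal N_\xi\oplus\cal N_\eta\to\cal V$ is an isomorphism at $P$. So $d(\xi,\eta)$ is the codimension of $(A^2\cap\xi)\oplus(A^2\cap\eta)$ in $A^2$.

Write $A^2=I\oplus J$ with $I=A^2\cap\eta$. The lines $\xi\neq\eta$ are the graphs of the $K$-linear maps $z:KJ\to KI$, and $U_\eta=\Hom_A(J,I)$ acts on them freely by translations. The codimension above is $\deg\cf$, where $\cf$ is the annihilator of $z$ modulo $U_\eta$. There are $|(A/\cf)^*|$ classes with annihilator $\cf$, and $\sum_\cf|(A/\cf)^*|u^{\deg\cf}=\Phi_A(u)$. The last assertion holds because $L(q^{1/2})\neq0$.
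\end{proof}

\begin{proof}[Proof of Theorem \ref{main zeta} (necessity)]
Put $\Gamma=\Gamma_A$. Let $\Gamma'$ be a conjugate of $\Gamma_{A'}$ that is commensurable with $\Gamma$, and let $\Lambda=\Gamma\cap\Gamma'$. The two lattices have the same cusps by Lemma \ref{lem cusps}.1. Their heights satisfy $h'_\xi=h_\xi+s(\xi)$, for a $\Lambda$-invariant function $s$ with integer values. Evaluating $h_\xi+h'_\eta$ on the geodesic gives
\[d(\xi,\eta)-\tfrac12s(\eta)=d'(\xi,\eta)+\tfrac12s(\xi).\]
For small $u>0$, raise $u$ to this exponent, divide by the order of the finite group $\Lambda_\xi\cap\Lambda_\eta$, and sum over the $\Lambda$-orbits of ordered pairs of distinct cusps. We compute the sum in two ways with Lemma \ref{lem pairs}, fixing first $\eta$ and then $\xi$. This yields
\[\Phi_A(u)\sum_\eta\frac{[\Gamma_\eta:\Lambda_\eta]}{[\Gamma_\eta:U_\eta]}\,u^{-s(\eta)/2}
=\Phi_{A'}(u)\sum_\xi\frac{[\Gamma'_\xi:\Lambda_\xi]}{[\Gamma'_\xi:U'_\xi]}\,u^{s(\xi)/2},\]
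where both sums run over the finitely many $\Lambda$-orbits of cusps. This is an identity between rational functions of $u^{1/2}$. The two sums are positive at $u=q^{-1/2}$. Comparing the orders of the poles at this point, we get $r(C)=r(C')$.
\end{proof}

\subsection{Comparison with Nagao's lattice}

Let $Y_0$ be the set of edge orbits of Nagao's lattice $\Gamma_{\F_q[t]}$. The quotient is a ray \cite[II.1.6]{Se}, so we identify $Y_0$ with $\Z_{\geq0}$ by means of the height. The operators $P_i$ act on $\cal F(Y_0)$ by \eqref{eq P seq}, except that $P_0\chi(0)=\chi(0)$, since all the edges at a vertex of height $0$ are equivalent. For the same reason, the constant term $\varphi$ of any $\chi\in\cal F(Y_0)$ satisfies
\begin{equation}\label{eq boundary}
\varphi(-1)=\varphi(0),
\end{equation}
and it agrees with $\chi$ on $\Z_{\geq0}$.

\begin{Prop}\label{prop nagao}
Let $Y$ be the set of edge orbits of $\Gamma_A$. There is an intertwiner $M_A:\cal F(Y)\to\cal F(Y_0)$ whose symbol consists of positive multiples of $a(\tau):=\tau^{-g}L(\tau/q^2)$.
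\end{Prop}

\begin{proof}
For an edge $\varepsilon$, let $N_\varepsilon(n)$ be the number of cusps $\xi$ with $h_\xi(\varepsilon)=n$. Put
\[Cf(n)=q^n\sum_{e=\Gamma_A\varepsilon}\mu(e)f(e)N_\varepsilon(n).\]
This is a sum over the orbits of pairs $(\xi,\varepsilon)$. Grouping them according to $\xi$, we find $C=\sum_jw_jC_j$, where $w_j=q^n\mu(e_{j,n})>0$ for any $n\geq n_0$. Let $M_Af$ be the restriction to $\Z_{\geq0}$ of the sequence $\varphi=a(\tau)Cf$. The map $f\mapsto\varphi$ commutes with the $P_i$. So $M_A$ is an intertwiner with the required symbol, provided that $\varphi$ always satisfies \eqref{eq boundary}.

Let $\varepsilon$ be given by a bundle $\cal V$ and a line $\ell$. Let $F_\ell(k)$ be the number of line subbundles of degree $k$ in $\cal V$ whose fiber at $P$ is $\ell$. Then $N_\varepsilon(2k)=F_\ell(k)$ and $N_\varepsilon(2k-1)=\sum_{\ell'\neq\ell}F_{\ell'}(k)$. Writing $a(\tau)=\sum_ka_k\tau^k$, we see that \eqref{eq boundary} holds as soon as $\sum_ka_kq^{2k}F_\ell(k)$ is independent of $\ell$. This number is the coefficient of $u^0$ in $a(q^2u)\hat F_\ell(u)$, where $\hat F_\ell(u)=\sum_kF_\ell(k)u^{-k}$.

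Let $\cal V(-P)\subset\cal V_\ell\subset\cal V$ be the bundle of sections whose value at $P$ lies in $\ell$. Consider the invertible subsheaves of $\cal V$ whose image in the fiber at $P$ is $\ell$. Each of them is obtained from a unique line subbundle by twisting down by an effective divisor that avoids $P$. Counting them gives
\[\zeta_A(u)\hat F_\ell(u)=\frac1{q-1}\sum_{\cal M\in\mathrm{Pic}(C)}\Big(q^{h^0(\cal V_\ell\otimes\cal M)}-q^{h^0(\cal V(-P)\otimes\cal M)}\Big)u^{\deg\cal M}.\]
Hence, for two lines $\ell$ and $\ell'$, we have $\zeta_A\cdot(\hat F_\ell-\hat F_{\ell'})=\sum_nG_nu^n$, with
\[G_n=\frac1{q-1}\sum_{\deg\cal M=n}\Big(q^{h^0(\cal V_\ell\otimes\cal M)}-q^{h^0(\cal V_{\ell'}\otimes\cal M)}\Big).\]
Since $a(q^2u)=q^{-2g}u^{-g}(1-qu)\zeta_A(u)$, it remains to prove that $G_g=qG_{g-1}$.

The determinant of $\cal V_\ell$ is $\cal O_C(-P)$, so its dual is $\cal V_\ell(P)$. If $\deg\cal M=g$, then $\cal V_\ell\otimes\cal M$ has Euler characteristic $1$. The Riemann-Roch Theorem gives
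\[h^0(\cal V_\ell\otimes\cal M)=1+h^0\big(\cal V_\ell\otimes\cal M^{-1}\otimes\Omega^1_C(P)\big),\]
and the same holds for $\ell'$. As $\cal M\mapsto\cal M^{-1}\otimes\Omega^1_C(P)$ is a bijection from the classes of degree $g$ to those of degree $g-1$, the result follows.
\end{proof}

When $r(C)>0$, the polynomial $a$ vanishes at $\lambda:=q^{3/2}$, so no non-zero multiple of it has non-negative coefficients. The next lemma allows us to divide out this zero. Fix $r\geq0$. Let $\cal T\subset\cal F(Y_0)$ be the space of functions $\chi$ such that $(\tau^*-\lambda)^r\chi(n)=0$ for all large $n$. It is stable under the $P_i$. Put $R=(Q+\lambda^2-\lambda Z)^r$, whose symbol is $(\tau-\lambda)^r(\tau^*-\lambda)^r$.

\begin{Lem}\label{lem resolvent}
The operator $R$ maps $\cal T$ bijectively onto the space of finitely supported functions on $Y_0$.
\end{Lem}

\begin{proof}
We may assume that $r>0$. If $R$ is not injective on $\cal T$, there is a non-zero $\chi\in\cal T$ killed by $Q+\lambda^2-\lambda Z$. Its constant term $\varphi$ is killed by $(\tau-\lambda)(\tau^*-\lambda)$ everywhere, and by $(\tau^*-\lambda)^r$ for large $n$. As $\lambda^2\neq Q$, it is killed by $\tau^*-\lambda$ for large $n$, and then for all $n$ by the first recurrence. That is, $\tau\varphi=q^{1/2}\varphi$.

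Put $c=\varphi(0)=\varphi(-1)$, so that $\varphi(1)=q^{1/2}c$ and $\varphi(-2)=q^{-1/2}c$. Equation \eqref{eq boundary} for $P_1\chi$ reads $\varphi(1)+q\varphi(0)=\varphi(-1)+q\varphi(-2)$, which gives $qc=c$. Hence $\varphi=0$, a contradiction.

For large $N$, the functions with $(\tau^*-\lambda)^r\chi(n)=0$ for all $n\geq N$ are freely determined by their first $N$ values. The operator $R$ maps them injectively into the space of functions supported on $\{0,\dots,N-1\}$. Both spaces have dimension $N$, and surjectivity follows.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{main zeta}]
Assume that $r(C)=r(C')=r$. Write $a=(\tau-\lambda)^rb$ and $a'=(\tau-\lambda)^rb'$ for the polynomials of Proposition \ref{prop nagao}. Both $b$ and $b'$ have the constant sign $(-1)^r$ on $(0,\infty)$. On finitely supported functions, define
\[M=M_{A'}^*\circ R^{-1}\circ M_A,\]
where $R^{-1}$ takes values in $\cal T$. This operator commutes with the $P_i$. The symbol of $M_{A'}^*$ is divisible by $(\tau^*-\lambda)^r$, so $M$ preserves finiteness of supports.

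Let us compute $M\one_e$ for $e=e_{j,n}$ with $n$ large. We have $M_A\one_e=w_j\,a(\tau)\one_n$. Let $\chi$ be the solution of $(\tau^*-\lambda)^r\chi=w_j\,b(\tau)\one_n$ that vanishes below the support of the right hand side. Then $\chi$ lies in $\cal T$ and vanishes near the origin of the ray, whence $R\chi=M_A\one_e$. It follows that $M\one_e=M_{A'}^*\chi$ vanishes on the body and is, along each cusp of $\Gamma_{A'}$, a fixed positive multiple of $b'(\tau^*)b(\tau)\one_n$. Thus $M$ is an intertwiner, and its symbol consists of positive multiples of $b'(Q/\tau)b(\tau)$.

This Laurent polynomial is positive on $(0,\infty)$. By P\'olya's theorem \cite[\S2.24]{HLP}, its product with $\tau^{-k}(\tau+q)^{2k}$ has non-negative coefficients for large $k$. This product gives the symbol of $M(Z+2q)^k$. The latter operator sends $1$ to a function fixed by both $P_i$, hence to a const, which is positive as one sees far along a cusp.

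Proposition \ref{prop positive} now provides an intertwiner whose kernel is non-negative, and positive on the labels of a chosen isomorphism between two stars. By Lemma \ref{lem cusps}.3, the cusp groups are residually finite and all the required shifts exist. We conclude by Proposition \ref{prop gluing}.
\end{proof}

\section{Examples}\label{sec examples}

\paragraph{Elliptic curves.}
For an elliptic curve $C$ we have $L(u)=1-tu+qu^2$, with $t=q+1-|C(\F_q)|$. So $\Gamma_A$ is commensurable with a conjugate of Nagao's lattice unless $|C(\F_q)|=(\sqrt q-1)^2$. The exception occurs, for instance, for the curve $y^2+y=x^3+\omega$ over $\F_4=\F_2(\omega)$, which has a single rational point. Both lattices then have one orbit of cusps, isomorphic cusp groups up to finite index, and dense commensurators, but no conjugates of them are commensurable.

\begin{Cor}\label{cor infinite}
For every $q$, the lattices $\Gamma_A$ form infinitely many commensurability classes up to conjugacy in $\Aut(X)$.
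\end{Cor}

\begin{proof}
By Honda-Tate theory, some abelian variety $B$ over $\F_q$ has $\sqrt q$ as a Frobenius eigenvalue. By \cite{Ga}, for each $n\geq2$ the variety $B^n$ contains a smooth geometrically integral curve $C$ through the origin whose Jacobian maps onto $B^n$. Then $r(C)\geq n$, and we apply Theorem \ref{main zeta}.
\end{proof}

\paragraph{A cusp without shifts.}
Let $(E_n)_{n\geq1}$ be a sequence of groups, each equal to $\Z/4$ or $(\Z/2)^2$, that is not eventually periodic. Put $\Delta_n=E_1\times\dots\times E_n$ and $\Delta=\bigcup_n\Delta_n$. The ray of groups $\Z/5,\Delta_1,\Delta_2,\dots$, with edge groups $1,\Delta_1,\Delta_2,\dots$, defines a geometrically finite lattice $\Gamma=\Z/5*\Delta$ on the $5$-regular tree. It is residually finite. A shift of length $s$ would give $E_n\simeq E_{n+s}$ for all large $n$, so $s=0$. By Theorem \ref{main criterion}, the commensurator of $\Gamma$ is not dense. Thus the condition on shifts does not follow from residual finiteness.

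\end{document}
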